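\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,url}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{{\bf Remark}}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Hilbert cubes and additive quadruples in the squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dietmann and Elsholtz proved that a Hilbert cube
$a_0+\{0,a_1\}+\cdots+\{0,a_d\}$ of squares in $[1,N]$ has dimension
$d\le 7\log\log N$ for large $N$. We strengthen this as follows.
\begin{itemize}
\item[a)] We show that $d\le 1.83\log\log N$ for large $N$, and
$d\le1.55\log\log N$ if the $a_i$ are distinct. For this we determine the
exact growth rate of cubes without four-term progressions.
\item[b)] We extend the bound $d=O(\log\log N)$ to an optimal inequality for
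all sets of squares: if the frequencies of $f$ are squares up to $N$, then
$\|f\|_4\ll(\log N)^{1/4}\|f\|_2$. This proves a conjecture of Bourgain. A
version for short intervals proves a conjecture of Cilleruelo and C\'ordoba.
\item[c)] We deduce an explicit bound for $d$ valid for every $N$, and the
bound $d\le 3.01\log(1+1/\varepsilon)$ when
$a_1+\cdots+a_d\le a_0^{1-\varepsilon}$.
\item[d)] An arbitrary cube of dimension $d$ contains
$O((8/3)^{d/2}(\log N)^{1/2})$ squares up to $N$.
\end{itemize}
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Results on cubes in the squares, discussion of methods}
For positive integers $a_0,a_1,\ldots,a_d$, the set
\[
 H(a_0;a_1,\ldots,a_d)=a_0+\{0,a_1\}+\cdots+\{0,a_d\}
\]
is called a Hilbert cube of dimension $d$. The generators $a_1,\ldots,a_d$
may repeat. One also allows $a_0=0$, in which case the empty sum is left out.
Since $H(0;a_1,\ldots,a_d)$ contains $H(a_1;a_2,\ldots,a_d)$, that case
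reduces to $a_0\ge1$ at the cost of one dimension. We write
$S_2=\{n^2:n\in\N\}$ for the set of positive squares.

It is a question of Brown, Erd\H{o}s and Freedman \cite{BEF} whether $S_2$
contains cubes of every dimension. For cubes in $S_2\cap[1,N]$, Hegyv\'ari and
S\'ark\"ozy \cite{HS} obtained $d=O((\log N)^{1/3})$. Dietmann and Elsholtz
lowered this to $O((\log\log N)^2)$ in \cite{DE12}, and then in \cite{DE15} to
\begin{equation}\label{old}
 d\le 7\log\log N
\end{equation}
for large $N$. This is the result quoted in the recent papers
\cite{BEU,DER}; for progress on other arithmetic sets see \cite{CMY,DER}.

The proof of \eqref{old} combines a bound of Gyarmati \cite{Gy} for sumsets in
the squares with the estimate $|H|\gg(4/3)^d$ for cubes without four-term
arithmetic progressions, which builds on an idea of Schoen \cite{Sch}.
Substituting the later sumset bound of Elsholtz and Wurzinger \cite{EW} would
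reduce the constant $7$ to $3.48$. Our first result goes further.

\begin{theorem}[Hilbert cubes in the squares]\label{thm:squares}
Let $N$ be sufficiently large, let $a_0\ge0$ and $a_1,\ldots,a_d\ge1$ be
integers, and suppose that $H(a_0;a_1,\ldots,a_d)\subset S_2\cap[1,N]$. Then
\[
 d\le\frac{2}{\log 3}\log\log N+O(\log\log\log N)\le 1.83\log\log N.
\]
If $a_1,\ldots,a_d$ are distinct, then
\[
 d\le\frac{3}{\log 7}\log\log N+O(\log\log\log N)\le 1.55\log\log N.
\]
\end{theorem}

The new ingredient is a description of all coincidences among the sums in a
cube without four-term progressions. Call $\rho\in\{-1,0,1\}^d$ a
\emph{relation} if $\sum_i\rho_ia_i=0$.

\begin{lemma}[Cubes without four-term progressions]\label{structure}
Let $a_0,\ldots,a_d$ be positive integers such that
$H=H(a_0;a_1,\ldots,a_d)$ contains no arithmetic progression of length $4$.
Then there are non-zero relations $\rho^{(1)},\ldots,\rho^{(t)}$, $t\ge0$,
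with pairwise disjoint supports, such that the relations are exactly the
vectors $\sum_j\eta_j\rho^{(j)}$ with $\eta_j\in\{-1,0,1\}$. If the supports
have sizes $\ell_1,\ldots,\ell_t$ and $d_0=d-\sum_j\ell_j$, then
\[
 |H|=2^{d_0}\prod_{j=1}^t(2^{\ell_j}-1).
\]
In particular $|H|\ge3^{d/2}$, and $|H|\ge7^{d/3}$ if $a_1,\ldots,a_d$ are
distinct.
\end{lemma}

\begin{remark}
Both lower bounds are attained. Take the generators $10^j,10^j$ for
$0\le j<d/2$, or $10^{2j},10^{2j+1},10^{2j}+10^{2j+1}$ for $0\le j<d/3$. All
subset sums then have decimal digits in $\{0,1,2\}$. A progression among them
is a progression in each digit, so it cannot have four distinct terms. For
other recent work on progression-free subset sums see Korsky \cite{Ko}.
\end{remark}

\subsection{An inequality for all sets of squares, and applications}
Put $e(\theta)=e^{2\pi i\theta}$, and let $\|\cdot\|_q$ denote the norm of
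$L^q[0,1]$. If $f(\theta)=\sum_{a\in A}e(a\theta)$, then $\|f\|_2^2=|A|$, and
$\|f\|_4^4$ is the number $E(A)$ of solutions of $a+b=a'+b'$ in $A$. A cube
with $2^d$ distinct elements has $E(H)\ge(3/2)^d|H|^2$. Thus the bound
$d=O(\log\log N)$ may be read as a bound for $E(A)/|A|^2$ for one special kind
of set of squares. We prove such a bound for every set of squares, and with
arbitrary weights.

\begin{theorem}[Additive quadruples in the squares]\label{thm:L4}
Let $f(\theta)=\sum_{n\ge1}c_ne(n^2\theta)$ with complex coefficients $c_n$.
\begin{itemize}
\item[a)] If $1\le X<Y$ are integers and $c_n=0$ for $n\notin[X,Y]$, then
\[
 \|f\|_4^4\le R(X,Y)\,\|f\|_2^4,\qquad\text{where}\quad
 R(X,Y)=2+\frac{\log(Y^2-X^2)}{\log\frac{Y+X}{Y-X}}.
\]
\item[b)] If $N\ge1$ and $c_n=0$ for $n^2>N$, then
\[
 \|f\|_4^4\le256\,(2+\log N)\,\|f\|_2^4.
\]
\end{itemize}
\end{theorem}

Part b) is optimal up to the constant, by the classical estimate
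$E(S_2\cap[1,N])\gg N\log N$. Bourgain conjectured that it holds with some
power of $\log N$; see \cite{Bo} and the survey \cite{CG}. The standard
argument with the divisor function gives the factor
$\exp(O(\log N/\log\log N))$.

If $0<\varepsilon\le1$ and $Y\le X+X^{1-\varepsilon}$, then
$R(X,Y)\le2+2/\varepsilon$. Hence part a) gives
$\|f\|_4\ll_\varepsilon\|f\|_2$ in this range, as conjectured by Cilleruelo
and C\'ordoba \cite{CC}. The best earlier result known to us is that of
Gabdullin \cite{Ga}, which covers $1-\varepsilon<(\sqrt5-1)/2$.

Since $|A|^4\le|A+A|\,E(A)$ by the Cauchy--Schwarz inequality, we also have
the following.

\begin{corollary}[Sumsets of squares]\label{cor:energy}
Every $A\subset S_2\cap[1,N]$ satisfies
\[
 E(A)\le256(2+\log N)|A|^2\qquad\text{and}\qquad
 |A+A|\ge\frac{|A|^2}{256(2+\log N)}.
\]
\end{corollary}

Returning to cubes, we obtain a sharpening of \eqref{old} which uses no sieve
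and holds for all $N$. For cubes of small diameter it does not depend on $N$
at all.

\begin{theorem}[Explicit bounds]\label{thm:explicit}
Let $a_0,\ldots,a_d$ be positive integers with
$H(a_0;a_1,\ldots,a_d)\subset S_2\cap[1,N]$. Then
\[
 d\le3.01\log(8+2.3\log N).
\]
If moreover $a_1+\cdots+a_d\le a_0^{1-\varepsilon}$ with $0<\varepsilon<1$,
then
\[
 d\le3.01\log(1+1/\varepsilon).
\]
\end{theorem}

We can also drop the hypothesis that the whole cube consists of squares.

\begin{theorem}[Squares in an arbitrary cube]\label{thm:count}
For every Hilbert cube $H$ of dimension $d$ and every $N\ge1$,
\[
 |H\cap S_2\cap[1,N]|\le16\,(2+\log N)^{1/2}\,(8/3)^{d/2}.
\]
\end{theorem}

Here $(8/3)^{1/2}=1.632\ldots$. So if a cube in $[1,N]$ has $2^d$ distinct
elements and $d\ge3\log\log N$, the proportion of squares in it is
exponentially small in $d$.

The proof of Theorem \ref{thm:L4} is elementary. On the representations of a
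fixed integer as $m^2-n^2$ we define a positive semidefinite kernel, using the
prime factorisation of $(m+n)/(m-n)$. Prime-by-prime positivity for the
representations of one integer is familiar from work on lattice points on
short arcs and on close divisors \cite{CC,Ga}. As far as we recall, a
positivity argument for the quotients $(m+n)/(m-n)$ also occurs in the 2026
solution of Problem 126 in \cite{Bl}. What is added here is that a
two-dimensional cube of squares has two pairs of parallel edges, and so gives
two values of the kernel. By an exact identity, Lemma \ref{identity}, their sum
is always negative. Only the diagonal terms can make up for this, and each of
them is at most $\log N$.

\begin{remark}
We do not prove that $d$ is bounded, nor that $d=o(\log\log N)$. Boundedness
follows from the Bombieri--Lang conjecture \cite{CG}, and hence from Vojta's
height inequality, a proof of which has been announced by OpenAI according to
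\cite{HMPY}. We have not examined that announcement and do not use it. If it
is confirmed, it will supersede Theorem \ref{thm:squares} for large $N$,
although the deduction in \cite{CG} gives no numerical bound. Theorems
\ref{thm:L4}, \ref{thm:explicit} and \ref{thm:count} make assertions which
boundedness alone does not provide.
\end{remark}

\section{Proofs of Lemma \ref{structure} and Theorem \ref{thm:squares}}

\begin{proof}[Proof of Lemma \ref{structure}]
Call a non-zero relation $\rho$ \emph{minimal} if
$\sum_{i\in J}\rho_ia_i\ne0$ for every non-empty proper subset $J$ of its
support. A non-zero relation which is not minimal splits into two non-zero
relations with disjoint supports. Hence every relation is a sum of minimal
relations with disjoint supports. For the first assertion it therefore
suffices to show that minimal relations $\rho,\rho'$ whose supports meet
satisfy $\rho'=\pm\rho$.

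Consider the disjoint sets
\begin{align*}
 J_1&=\{i:\rho_i=\rho_i'\ne0\}, & J_2&=\{i:\rho_i=-\rho_i'\ne0\},\\
 J_3&=\{i:\rho_i\ne0,\ \rho_i'=0\}, & J_4&=\{i:\rho_i=0,\ \rho_i'\ne0\},
\end{align*}
and put $u=\sum_{i\in J_1}\rho_ia_i$ and $v=\sum_{i\in J_2}\rho_ia_i$. As
$\rho$ and $\rho'$ are relations,
\[
 \sum_{i\in J_3}\rho_ia_i=-(u+v),\qquad \sum_{i\in J_4}\rho_i'a_i=-(u-v).
\]
A number $w=\sum_{i\in J}\pm a_i$ is the difference of two subset sums of
$(a_i)_{i\in J}$, so these subset sums contain a translate of $\{0,w\}$. It
follows that $H$ contains a translate of
\[
 \{0,u\}+\{0,v\}+\{0,u+v\}+\{0,u-v\}.
\]
This set contains $0,u,2u,3u$, and it also contains $u-v,u,u+v,u+2v$. Hence
$u=v=0$. One of $J_1,J_2$ is non-empty, and by minimality it is the whole
support of both $\rho$ and $\rho'$. Thus $\rho'=\pm\rho$.

Let $\pm\rho^{(1)},\ldots,\pm\rho^{(t)}$ be the minimal relations, with
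supports $I_1,\ldots,I_t$. Two vectors in $\{0,1\}^d$ give the same element of
$H$ if and only if they agree outside $\bigcup_jI_j$ and differ by $0$ or
$\pm\rho^{(j)}$ on each $I_j$. Exactly one unordered pair of points of
$\{0,1\}^{I_j}$ differs by $\pm\rho^{(j)}$. This proves the formula for $|H|$.

Finally, $\ell_j\ge2$ because the $a_i$ are positive, and $\ell_j=2$ forces
two generators to be equal. The quantity
$(2^\ell-1)^{1/\ell}=2(1-2^{-\ell})^{1/\ell}$ increases with $\ell$ and is
less than $2$, which gives the two lower bounds.
\end{proof}

By a theorem of Fermat and Euler (see \cite[p.~440]{Di}), no four distinct
squares are in arithmetic progression. So Lemma \ref{structure} applies to
every cube in $S_2$.

The next lemma is, up to the constants, due to Elsholtz and Wurzinger
\cite{EW}. We include the short proof.

\begin{lemma}\label{sumset}
Let $N$ be sufficiently large and $k=\lceil2\log\log N\rceil$. If
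$A,B\subset\Z$ satisfy $A+B\subset S_2\cap[1,N]$ and $|B|\ge k$, then
$|A|\le72k^2\log N$.
\end{lemma}

\begin{proof}
We may assume that $A$ is non-empty and $|B|=k$. Put $x=(12k\log N)^2$, so
that $2^k\ge\sqrt x$ for large $N$. Let $\mathcal P$ be the set of odd primes
$p\le x$ modulo which the elements of $B$ are distinct. The differences of
elements of $B$ are less than $N$, so the prime number theorem gives
\[
 \Theta:=\sum_{p\in\mathcal P}\log p\ge(1-o(1))x-k^2\log N\ge x/2.
\]
Let $p\in\mathcal P$ and let $\chi$ be the Legendre symbol modulo $p$. Outside
the $k$ classes $-b$, $b\in B$, each $a\in A$ has $\chi(a+b)=1$ for all
$b\in B$. By Weil's bound \cite[Chapter 11]{IK}, the number of classes modulo
$p$ which meet $A$ is at most
\[
 k+2^{-k}\sum_{a\bmod p}\ \prod_{b\in B}(1+\chi(a+b))
 \le k+2^{-k}p+k\sqrt p\le 3k\sqrt x=:\nu.
\]
A translate of $A$ lies in $[1,N]$, and $\Theta/\nu\ge2\log N$. Gallagher's
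larger sieve \cite{Gal} now yields
\[
 |A|\le\frac{\Theta-\log N}{\Theta/\nu-\log N}\le2\nu=72k^2\log N.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:squares}]
We may assume that $a_0\ge1$. With $k$ as above let
$r=\lceil2\log k/\log3\rceil$, so that $r=O(\log\log\log N)$. There is nothing
to prove if $d\le r$. Otherwise put
\[
 A=H(a_0;a_{r+1},\ldots,a_d),\qquad B=\{0,a_1\}+\cdots+\{0,a_r\}.
\]
Lemma \ref{structure}, applied to $a_0+B$, shows that $|B|\ge3^{r/2}\ge k$.
Lemmas \ref{structure} and \ref{sumset} then give
\[
 3^{(d-r)/2}\le|A|\le72k^2\log N.
\]
For distinct generators the left-hand side can be replaced by $7^{(d-r)/3}$.
It remains to take logarithms and to note that $2/\log3=1.8204\ldots$ and
$3/\log7=1.5416\ldots$.
\end{proof}

\section{Proof of Theorem \ref{thm:L4}}

\subsection{Preparations}
For a positive rational $x=r/s$ in lowest terms, define
\[
 L(x)=\begin{cases}\log(rs)&\text{if $rs$ is odd},\\
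 \log(2rs)&\text{if $rs$ is even}.\end{cases}
\]
In terms of the $p$-adic valuations $v_p$ this reads
\begin{equation}\label{Lval}
 L(x)=\sum_p|v_p(x)|\log p+\mathbf 1_{v_2(x)\ne0}\log2.
\end{equation}
For $y>1$ put $\sigma(y)=(y+1)/(y-1)$. A direct calculation gives
\begin{equation}\label{four}
 \Bigl(y-\frac1y\Bigr)\Bigl(\sigma(y)-\frac1{\sigma(y)}\Bigr)=4.
\end{equation}

\begin{lemma}\label{sigma}
For rational $y>1$ we have
$L(\sigma(y))-L(y)=\log\bigl(\frac12(y-1/y)\bigr)$.
\end{lemma}

\begin{proof}
Write $y=r/s$ in lowest terms. If $rs$ is even, then $r+s$ and $r-s$ are odd
and coprime, so $L(\sigma(y))=\log(r^2-s^2)$ and $L(y)=\log(2rs)$. If $rs$ is
odd, then $(r+s)/2$ and $(r-s)/2$ are coprime and of opposite parity, so
$L(\sigma(y))=\log((r^2-s^2)/2)$ and $L(y)=\log(rs)$. In both cases the
difference is $\log((r^2-s^2)/(2rs))$.
\end{proof}

For $a\in\N$, let $\mathcal E_a$ be the finite set of pairs $(m,n)\in\N^2$
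with $m^2-n^2=a$. For $P=(m,n)\in\mathcal E_a$ put
\[
 u_P=\frac{m+n}{m-n}=\frac{(m+n)^2}{a}.
\]
If $P,Q\in\mathcal E_a$, then $u_Pu_Q$ and $u_Q/u_P$ are squares of rationals,
so we may define
\[
 K(P,Q)=L\bigl(\sqrt{u_Pu_Q}\bigr)-L\bigl(\sqrt{u_Q/u_P}\bigr).
\]
Since $L(1/x)=L(x)$, the kernel $K$ is symmetric.

\begin{lemma}\label{positive}
For all $a\in\N$ and all real numbers $w_P$ we have
\[
 \sum_{P,Q\in\mathcal E_a}w_Pw_QK(P,Q)\ge0.
\]
Moreover, $K(P,P)\le\log a$ for $P\in\mathcal E_a$.
\end{lemma}

\begin{proof}
For $j\ge1$ and $\alpha\in\Z$ put
$s_j(\alpha)=\sgn(\alpha)\mathbf 1_{|\alpha|\ge j}$ and
$t_j(\alpha)=\sgn(\alpha)\mathbf 1_{|\alpha|=j}$. For all integers
$\alpha,\beta$,
\begin{align*}
 \tfrac12|\alpha+\beta|-\tfrac12|\alpha-\beta|
 &=\sgn(\alpha\beta)\min(|\alpha|,|\beta|)
 =\sum_{j\ge1}s_j(\alpha)s_j(\beta),\\
 \mathbf 1_{\alpha+\beta\ne0}-\mathbf 1_{\alpha-\beta\ne0}
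 &=\mathbf 1_{\alpha=\beta}-\mathbf 1_{\alpha=-\beta}
 =\sum_{j\ge1}t_j(\alpha)t_j(\beta).
\end{align*}
Take $\alpha=v_p(u_P)$ and $\beta=v_p(u_Q)$. By \eqref{Lval}, the quadratic
form in the lemma equals
\[
 \sum_p\log p\sum_{j\ge1}\Bigl(\sum_Pw_Ps_j(v_p(u_P))\Bigr)^2
 +\log2\sum_{j\ge1}\Bigl(\sum_Pw_Pt_j(v_2(u_P))\Bigr)^2,
\]
which is non-negative.

Next, $K(P,P)=L(u_P)$. Let $P=(m,n)$ and $g=\gcd(m+n,m-n)$. The numerator and
denominator of $u_P$ have product $a/g^2$. If this is odd, then
$L(u_P)\le\log a$. If it is even, then $m+n$ and $m-n$ are both even, so
$g\ge2$ and $L(u_P)=\log(2a/g^2)<\log a$.
\end{proof}

\subsection{An identity for two-dimensional cubes}
Let $\mathcal Q$ be the set of $(n_0,n_1,n_2,n_3)\in\N^4$ with
\[
 n_0^2+n_3^2=n_1^2+n_2^2,\qquad n_0<n_1,\quad n_0<n_2.
\]
For such a quadruple $n_3>\max(n_1,n_2)$; we allow $n_1=n_2$. The pairs
$(n_1,n_0)$ and $(n_3,n_2)$ lie in a common set $\mathcal E_a$, and the pairs
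$(n_2,n_0)$ and $(n_3,n_1)$ lie in a common set $\mathcal E_b$.

\begin{lemma}\label{identity}
If $(n_0,n_1,n_2,n_3)\in\mathcal Q$, then $n_1n_2>n_0n_3$ and
\begin{align*}
 K\bigl((n_1,n_0),(n_3,n_2)\bigr)+K\bigl((n_2,n_0),(n_3,n_1)\bigr)
 &=\log\frac{n_1n_2-n_0n_3}{n_1n_2+n_0n_3}\\
 &\le-2\log\frac{n_3+n_0}{n_3-n_0}.
\end{align*}
\end{lemma}

\begin{proof}
Put $a=n_1^2-n_0^2=n_3^2-n_2^2$, $P=(n_1,n_0)$, $Q=(n_3,n_2)$ and
\[
 y=\frac{n_3+n_2}{n_1+n_0}=\frac{n_1-n_0}{n_3-n_2},\qquad
 z=\frac{n_3+n_1}{n_2+n_0}.
\]
Then $y,z>1$ and $\sqrt{u_Q/u_P}=y$. Further,
\[
 \sqrt{u_Pu_Q}=\frac{n_3+n_2}{n_1-n_0}=\frac{n_1+n_0}{n_3-n_2}
 =\frac{(n_3+n_1)+(n_2+n_0)}{(n_3+n_1)-(n_2+n_0)}=\sigma(z),
\]
where the third fraction comes from adding the numerators and the denominators
of the first two. So the first value of $K$ in the lemma is
$L(\sigma(z))-L(y)$. Interchanging $n_1$ and $n_2$ interchanges $y$ and $z$,
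so the second is $L(\sigma(y))-L(z)$. By Lemma \ref{sigma} and \eqref{four},
their sum is
\[
 \log\frac{(y-1/y)(z-1/z)}{4}=\log\frac{y-1/y}{\sigma(z)-1/\sigma(z)}.
\]
The expressions above give
\begin{align*}
 y-\frac1y&=\frac{n_3+n_2}{n_1+n_0}-\frac{n_3-n_2}{n_1-n_0}
 =\frac{2(n_1n_2-n_0n_3)}{a},\\
 \sigma(z)-\frac1{\sigma(z)}&=\frac{n_3+n_2}{n_1-n_0}-\frac{n_3-n_2}{n_1+n_0}
 =\frac{2(n_1n_2+n_0n_3)}{a}.
\end{align*}
This proves the identity, and $n_1n_2>n_0n_3$ because $y>1$. Finally,
$(t-n_0n_3)/(t+n_0n_3)$ increases with $t>0$, and
$n_1n_2\le\frac12(n_1^2+n_2^2)=\frac12(n_0^2+n_3^2)$. This gives the
inequality.
\end{proof}

For example, for the cube $\{1^2,4^2,7^2,8^2\}$ the two values of $K$ are
$\log(5/3)$ and $\log(1/3)$, and $(28-8)/(28+8)=5/9$.

\subsection{Completion of the proof}
Replacing each $c_n$ by $|c_n|$ preserves $\|f\|_2$ and does not decrease
$\|f\|_4$. We may therefore assume in both parts that $c_n\ge0$ and
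$\sum_nc_n^2=1$.

\begin{proof}[Proof of Theorem \ref{thm:L4} a)]
For $P=(m,n)$ put $w_P=c_mc_n$, and let
\[
 D=\sum_{m>n}c_m^2c_n^2\le\frac12,\qquad
 T=\sum_{\mathcal Q}c_{n_0}c_{n_1}c_{n_2}c_{n_3}.
\]
The map $(n_0,n_1,n_2,n_3)\mapsto\{(n_1,n_0),(n_3,n_2)\}$ is a bijection from
$\mathcal Q$ onto the collection of all two-element subsets of the sets
$\mathcal E_a$. By Parseval's identity for $|f|^2$,
\begin{equation}\label{parseval}
 \|f\|_4^4=1+2\sum_{a\ge1}\Bigl(\sum_{P\in\mathcal E_a}w_P\Bigr)^2
 =1+2D+4T\le2+4T.
\end{equation}
Sum the inequality of Lemma \ref{positive} over $a$. Only $a\le Y^2-X^2$
contribute, so
\[
 0\le D\log(Y^2-X^2)
 +2\sum_{\mathcal Q}c_{n_0}c_{n_1}c_{n_2}c_{n_3}
 K\bigl((n_1,n_0),(n_3,n_2)\bigr).
\]
Both $\mathcal Q$ and the weight $c_{n_0}c_{n_1}c_{n_2}c_{n_3}$ are invariant
under interchanging $n_1$ and $n_2$. We may therefore replace
$2K((n_1,n_0),(n_3,n_2))$ by the sum of the two values of $K$ in Lemma
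\ref{identity}. A quadruple of non-zero weight has $X\le n_0<n_3\le Y$, and
hence $\frac{n_3+n_0}{n_3-n_0}\ge\frac{Y+X}{Y-X}$. We conclude that
\[
 0\le\frac12\log(Y^2-X^2)-2T\log\frac{Y+X}{Y-X}.
\]
This says that $4T\le R(X,Y)-2$, and the claim follows from \eqref{parseval}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:L4} b)]
For $j\ge0$ let $f_j$ be the part of $f$ with $2^j\le n<2^{j+1}$, and put
$f_{-1}=0$. If $X<Y\le\min(2X,\sqrt N)$, then $(Y+X)/(Y-X)\ge3$, so
$R(X,Y)\le2+\log N$. Thus
\begin{equation}\label{dyadic}
 \|f_j\|_4^2\le(2+\log N)^{1/2}\|f_j\|_2^2,
\end{equation}
by part a) if $f_j$ has at least two terms, and trivially otherwise.

Now $\|f\|_4^4$ is the sum of $c_{m_1}c_{m_2}c_{m_3}c_{m_4}$ over the
solutions of $m_1^2+m_2^2=m_3^2+m_4^2$. One of the eight symmetries of this
equation takes any given solution to one in which $m_1$ is largest and
$m_3\ge m_4$. Then $m_1/\sqrt2\le m_3\le m_1$, so $m_3$ lies in the same
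dyadic block as $m_1$ or in the preceding one. As all coefficients are
non-negative, H\"older's inequality gives
\begin{align*}
 \|f\|_4^4&\le8\sum_{j\ge0}\int_0^1
 f_j\,\overline{(f_j+f_{j-1})}\,|f|^2\,d\theta\\
 &\le8\|f\|_4^2\sum_{j\ge0}\|f_j\|_4\bigl(\|f_j\|_4+\|f_{j-1}\|_4\bigr)
 \le16\|f\|_4^2\sum_{j\ge0}\|f_j\|_4^2.
\end{align*}
By \eqref{dyadic} and $\sum_j\|f_j\|_2^2=1$ we obtain
$\|f\|_4^2\le16(2+\log N)^{1/2}$.
\end{proof}

\section{Proofs of Theorems \ref{thm:explicit} and \ref{thm:count}}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
We may assume that $d\ge1$. The frequencies of
\[
 f(\theta)=e(a_0\theta)\prod_{i=1}^d(1+e(a_i\theta))
\]
are the elements of the cube. We first show that
\begin{equation}\label{ratio}
 \|f\|_4^4\ge(35/18)^{d/2}\|f\|_2^4.
\end{equation}
We use the notation of Lemma \ref{structure}. The quantity $\|f\|_2^2$ counts
the ordered pairs of vectors in $\{0,1\}^d$ whose difference is a relation, so
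\[
 \|f\|_2^2=2^{d_0}\prod_j(2^{\ell_j}+2).
\]
Likewise $\|f\|_4^4$ counts the quadruples $v_1,\ldots,v_4\in\{0,1\}^d$ for
which $v_1+v_2-v_3-v_4$ is orthogonal to $(a_1,\ldots,a_d)$. This holds in
particular if $v_1+v_2-v_3-v_4=\sum_j\eta_j\rho^{(j)}$ with integers
$|\eta_j|\le2$. In a single coordinate, the value $0$ arises in six ways, each
of $\pm1$ in four ways, and each of $\pm2$ in one way. Therefore
\[
 \frac{\|f\|_4^4}{\|f\|_2^4}\ge\Bigl(\frac32\Bigr)^{d_0}
 \prod_j\frac{6^{\ell_j}+2\cdot4^{\ell_j}+2}{(2^{\ell_j}+2)^2}.
\]
A factor with $\ell_j=2$ equals $35/18$. A factor with $\ell_j=\ell\ge3$ is at
least $(3/2)^\ell$, because
\[
 (3/2)^\ell(2^\ell+2)^2=6^\ell+4\cdot3^\ell(1+2^{-\ell})
 \le6^\ell+\tfrac92\cdot3^\ell\le6^\ell+2\cdot4^\ell.
\]
As $(3/2)^2>35/18$, this proves \eqref{ratio}. Note that
$2/\log(35/18)<3.01$.

For the first assertion, observe that the coefficients of $f$ are non-negative
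and symmetric about $\mu=a_0+\frac12(a_1+\cdots+a_d)$. Let $g$ consist of the
terms of $f$ with frequency greater than $\mu$, together with half of the term
with frequency $\mu$, if there is one. Then
$f(\theta)=g(\theta)+e(2\mu\theta)\overline{g(\theta)}$, whence
$\|f\|_4\le2\|g\|_4$ and $\|f\|_2^2\ge2\|g\|_2^2$. Let $X^2$ and $Y^2$ be the
smallest and largest frequencies of $g$. Both lie in $[\mu,2\mu]$, so if $X<Y$
then $(Y+X)/(Y-X)\ge3+2\sqrt2$. By \eqref{ratio} and Theorem \ref{thm:L4} a),
\[
 \Bigl(\frac{35}{18}\Bigr)^{d/2}\le4\,\frac{\|g\|_4^4}{\|g\|_2^4}
 \le8+\frac{4\log N}{\log(3+2\sqrt2)}\le8+2.3\log N.
\]
If $X=Y$, then $\|g\|_4=\|g\|_2$ and the same bound holds.

For the second assertion, write $a_0=X^2$ and $a_0+a_1+\cdots+a_d=Y^2$. Then
$3\le Y^2-X^2\le a_0^{1-\varepsilon}$, and
\[
 \frac{Y+X}{Y-X}=\frac{(Y+X)^2}{Y^2-X^2}\ge a_0^{\varepsilon}.
\]
Hence $R(X,Y)\le2+(1-\varepsilon)/\varepsilon=1+1/\varepsilon$. Theorem
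\ref{thm:L4} a), applied to $f$, and \eqref{ratio} give
$(35/18)^{d/2}\le1+1/\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Let $A=H\cap S_2\cap[1,N]$. Choose $V\subset\{0,1\}^d$ such that
$v\mapsto a_0+\sum_iv_ia_i$ maps $V$ bijectively onto $A$. On $[0,1]^d$ put
\[
 F(\theta)=\sum_{v\in V}e(v\cdot\theta),\qquad
 G(\theta)=\prod_{i=1}^d(1+e(\theta_i)).
\]
Distinct additive quadruples in $V$ give distinct additive quadruples in $A$,
so $\|F\|_4^4\le E(A)$. Also $\|G\|_4^4=6^d$. For each $v\in\{0,1\}^d$, the
equation $v+w=w'+w''$ has exactly $3^d$ solutions $w,w',w''\in\{0,1\}^d$. By
H\"older's inequality,
\[
 3^d|A|=\int_{[0,1]^d}FG\overline{G}^{\,2}\,d\theta\le E(A)^{1/4}6^{3d/4}.
\]
Together with Corollary \ref{cor:energy} this gives
\[
 (3/8)^d|A|^4\le E(A)\le256(2+\log N)|A|^2,
\]
and the theorem follows.
\end{proof}

\end{document}
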